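# Graph Isomorphism is fixed-parameter tractable in the maximum degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides isomorphism of $n$-vertex graphs of maximum degree $d$ in time $2^{d^{O(1)}}n^{O(1)}$. More generally, we decide isomorphism of graphs excluding $K_h$ as a topological subgraph in time $2^{h^{O(1)}}n^{O(1)}$. Both results follow from a fixed-parameter algorithm for string and hypergraph isomorphism under permutation groups with bounded composition factors.

## 1. Introduction

Luks [Lu82] showed that isomorphism of graphs of maximum degree $d$ can be tested in polynomial time for every fixed $d$. Babai, Kantor and Luks [BKL] lowered the exponent to $O(d/\log d)$. Grohe, Neuen and Schweitzer [GNS], building on Babai [Ba], lowered it to $\operatorname{polylog} d$, and a recent preprint of Hajiaghayi and JafariRaviz [HJ] obtains $O(\log d)$. It has remained open whether the exponent can be made independent of $d$.

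Fixed-parameter algorithms are known for treewidth [LPPS17] and for genus (see [N3]). Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [LPPS22] generalized both with an $f(h)n^{O(1)}$ algorithm for $K_h$-minor-free graphs, where $f$ is not known to be computable. Following the survey [GN], they name two remaining open parameters: maximum degree, and the size of an excluded topological subgraph. For the latter, the known bounds are $n^{f(h)}$ [GM] and $n^{\operatorname{polylog}h}$ [N2]. We solve both problems.

**Theorem 1.** *Isomorphism of $n$-vertex graphs of maximum degree $d$ can be decided in time $2^{d^{O(1)}}n^{O(1)}$.*

**Theorem 2.** *Isomorphism of $n$-vertex graphs excluding $K_h$ as a topological subgraph can be decided in time $2^{h^{O(1)}}n^{O(1)}$.*

Theorem 2 includes $K_h$-minor-free graphs, for which no computable parameter dependence was known.

Let $\Gamma_d$ be the class of finite groups all of whose composition factors embed in $\mathrm{Sym}(d)$. It is closed under subgroups and quotients. Our main result is the following.

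**Theorem 3.** *Let $G\le \mathrm{Sym}(n)$ be a $\Gamma_d$-group, and let $\mathcal E,\mathcal E'$ be families of at most $m$ subsets of $\{1,\dots,n\}$. Then $\{g\in G: g\mathcal E=\mathcal E'\}$ can be computed in time $2^{d^{O(1)}}(n+m)^{O(1)}$.*

The previous bounds were $(n+m)^{\operatorname{polylog}d}$ [N1] and, for strings, $n^{O(\log d)}$ [HJ]. All our algorithms are deterministic, and all implied constants are absolute. The classification of finite simple groups enters through facts (F1), (F2) and (F4) below. Unlike [LPPS22], we do not treat canonical labeling.

**Method.** Luks's recursion pays a factor depending on $d$ at each of up to $\log n$ levels. We avoid this recursion. Since subgroup chains are short, it suffices to find *one* proper subgroup of $G$ containing the automorphism group. To do so we transform the input equivariantly through a sequence of objects, none of them $G$-invariant, whose size never increases. Eventually the stabilizer can be read off (Section 5).

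Each transformation solves isomorphism problems only in groups of order $n^{d^{O(1)}}$. These are still too large to enumerate. The hard case is a linear action on a tensor product of many small spaces. There we turn a vector into non-invariant operators on about half of the tensor factors. The dimension stays about the same, while the acting group shrinks (Section 4).

The proof borrows several ideas: towers of groups [FHL], dynamic programming with cosets [ADKT], Clifford-theoretic reductions for matrix groups [Lu92], the case analysis of the O'Nan–Scott theorem [Sc], and Praeger's normal-quotient method for locally primitive graphs.

## 2. Preliminaries

Throughout, $d,n\ge2$ and $G\le\mathrm{Sym}(n)$ is a $\Gamma_d$-group. We compute with subgroups of $G$ given by generators. Actions are on the left, and $H^Z$ is the group induced by $H$ on $Z$. The *transporter* $H_{x\to y}=\{h\in H:hx=y\}$ is empty or a coset of $H_x$. Logarithms have base 2 unless indicated.

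The letter $c$ denotes a quantity $d^{O(1)}$, not always the same one. A number is *bounded* if it is at most $2^c$, and *small* if it is at most $2^cn^{O(1)}$. *Efficiently* means in a small number of steps.

A quotient $H/R$ is *thin* if its order is at most $n^c$. It is *narrow* if all its chief factors have bounded order. A chief factor $S^w$, with $S$ simple, has *width* $w$.

A *diagonal* of a product of nonabelian simple groups is a subgroup projecting isomorphically onto every factor. Equivalently, it is a compatible family of isomorphisms between the factors. Two diagonals are conjugate in the product exactly when these isomorphisms agree modulo inner automorphisms.

We use the following facts.

* **(F1)** A primitive $\Gamma_d$-group of degree $m$ has order at most $m^c$ [BCP, LS]. By induction on orbits and blocks, every $\Gamma_d$-group of degree $w$ has order at most $2^{cw}$.
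* **(F2)** For $T$ nonabelian simple, $\mathrm{Out}\,T$ has a series of normal subgroups whose factors are abelian with at most two generators. (See [GLS, Theorem 2.5.12] for Lie type; otherwise $|\mathrm{Out}\,T|\le4$.) If $T\in\Gamma_d$, then $|\mathrm{Aut}\,T|\le |T|^{\log|T|}$ is bounded.
* **(F3)** Suppose a subgroup of a product of nonabelian simple groups has trivial or surjective projection to each factor. Then it is a direct product of diagonals of disjoint subproducts, called its *strips* [Sc].
* **(F4)** In permutation groups, the following take polynomial time: membership, blocks, evaluating homomorphisms given on generators, chief series through given normal subgroups, and simple factors of chief factors. So do computing $M\cap K$ and factoring elements of $MK$, for $M$ normal. A subgroup with a membership test can be computed, with a transversal, in time polynomial in $n$ and its index [FHL, KL, Ró, Se].
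* **(F5)** Over a finite field of characteristic $p$, one can compute radicals and primitive central idempotents of matrix algebras, proper submodules, and module isomorphisms, deterministically in time polynomial in $p$ and the input size [Ró, BL].
* **(F6)** Chief factors of a permutation group of degree $m$ have width at most $m-1$, because $p^m\nmid m!$ for every prime $p$.

A *bundle* is an equivariant map $Z\to I$. A *section* chooses one point $x_i$ over each $i\in I$. For $H\le J$ and an $H$-set $Z$, the sections of the *induced bundle* $J\times_HZ\to J/H$ are the functions $f:J\to Z$ with $f(jh)=h^{-1}f(j)$. The action is $(jf)(j')=f(j^{-1}j')$. Transporters in $J$ between points of this bundle are translates of transporters in $H$ between points of $Z$.

## 3. Irreducible linear groups

**Lemma 4.** *Let $k$ be a finite field of characteristic $p\le d$. Let $V$ be an irreducible $kH$-module, with $D=\dim_kV$ and with $\ell=\dim_{\mathbb F_p}V$ small. We can efficiently find one of the following.*

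* **(a)** *A decomposition $V=V_1\oplus\dots\oplus V_t$, $t\ge2$, whose summands $H$ permutes transitively.*
* **(b)** *A field $k\subseteq F\subseteq\mathrm{End}_kV$ normalized by $H$, and a series $1=N_0<\dots<N_s=H_0:=C_H(F)$ whose factors are chief factors of $H$, such that the $F$-span $A_i$ of $N_i^V$ is central simple over $F$ for every $i$.*

*In case (b), let $B_i=C_{A_i}(A_{i-1})\cong M_{m_i}(F)$, and let $Q_i$ be the group induced on $B_i$ by conjugation with $H_0$. Then:*

1. *$|Q_i|\le m_i^c$. If $m_i>1$, then $H^V$ has a chief factor of order at least $m_i^2$.*
2. *$H_0^V$ contains at most $2^c\ell$ scalars from $F$, and has order at most $D^c$ modulo them. In particular $|H^V|\le(2\ell)^c$. The kernel of $H$ on $V$ can be computed efficiently.*
3. *Every chief factor of $H^V$ has width at most $D$.*

*Proof.* Start with $F=k$, and take a chief series of $H$ through $H_0$. Since $H$ normalizes $A_i$, the space $(\operatorname{rad}A_i)V$ is a proper submodule, so $A_i$ is semisimple. If its centre is not a field, the images of its primitive central idempotents give (a). If its centre is a field larger than $F$, restart with that field. Thus we reach (a) or (b).

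Assume (b). Then $A_i=A_{i-1}\otimes_FB_i$, so $\prod m_i\le D$. Fix $i$ with $m=m_i>1$, and put $M=N_i/N_{i-1}$. By the Skolem–Noether theorem, each $u\in N_i$ acts as some $a_u\otimes b_u$. The $b_u$ span $B_i$, and $u\mapsto b_uF^*$ is an $H$-equivariant homomorphism $M\to \mathrm{PGL}_m(F)$. It is nontrivial, hence injective. So $M$ is a chief factor of $H^V$, and $|M|\ge m^2$.

An element of $H_0$ centralizing $M$ multiplies the $b_u$ by a linear character of $M$. Hence $Q_i$ has a normal subgroup embedded in $\mathrm{Hom}(M,F^*)$, with quotient $H_0^M$. We show that $|Q_i|\le m^c$ and that the $H$-chief factors of $Q_i$ have width at most $m$.

*Suppose $M=T^w$ is nonabelian.* Lifts of distinct simple factors commute, because $T$ is perfect. They span $w$ mutually commuting subalgebras which generate $B_i$. Each is noncommutative, and each is central simple since its radical and centre lie in those of $B_i$. Thus $m\ge2^w$. Also $Q_i\le\mathrm{Aut}\,T\wr\mathrm{Sym}(w)$. Now (F1), (F2) and (F6) give $|Q_i|\le m^c$ and widths at most $2w\le m$.

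*Suppose $M$ is an elementary abelian $r$-group.* The commutators $[b_u,b_v]\in F^*$ define an alternating form on $M$. It is nondegenerate because $B_i$ has centre $F$. The $b_u$, $u\in M$, are then eigenvectors for distinct characters of $M$, so they are linearly independent. Thus $|M|=m^2$, $m=r^a$, and $H_0^M\le\mathrm{Sp}_{2a}(r)$. Applying (F1) to the primitive group $M\rtimes H^M$ gives $|Q_i|\le m^c$.

Factors inside $\mathrm{Hom}(M,F^*)$ have width at most $2a\le m$. Consider a section $S^w$, with $S$ simple, of $\mathrm{Sp}_{2a}(r)$. That group has order $r^{a^2}\prod_{j\le a}(r^{2j}-1)$. If a prime $r'\ne r$ divides $|S|$, then
$$w\le\lfloor a(a+1)\log_{r'}r\rfloor\le r^a.$$
(Check $a\le3$ directly and then use induction.) Otherwise $w\le a^2$, which is at most $r^a$ unless $r^a=8$. In that case $w\le8$, because the Sylow subgroup of order $2^9$ is nonabelian.

The kernel of $H_0^V\to\prod Q_i$ is central in $A_s$, so it lies in $F^*$. Let $f=[F:\mathbb F_p]\le\ell$. For a prime $r\ne p$, lifting the exponent shows that the $r$-part of $p^f-1$ is at most $p^{2r}$ times the $r$-part of $f$. Only primes $r\le d$ divide $|H|$, so this kernel has order at most $2^c\ell$. It is cyclic, and $H/H_0$ is cyclic of order at most $D$. This proves all the stated bounds.

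It remains to compute the kernel on $V$. For each $i$ with $m_i>1$, let $u$ range over $M$ in the abelian case, and over the union of its simple factors otherwise. The lines $Fb_u$ form a small $H_0$-set. The subgroup fixing all these lines has orbits of size at most $d$ on the vectors $b_u$. So we can stabilize the lines, then the $b_u$, and finally remove the scalars, through a tower of subgroups of small successive indices. ∎

## 4. Transporters in thin groups

**Lemma 5.** *If $H/R$ is thin, we can efficiently find $R\le H_0\le H$ such that $|H:H_0|\le n$ and $H_0/R$ is narrow.*

*Proof.* Begin with $H_0=H$ and a chief series from $R$ to $H$. We shrink $H_0$ and refine the series. Its terms stay normalized by $H_0$, and we always refine until no factor has a proper nontrivial $H_0$-invariant normal subgroup.

A factor $M$ of width $w\ge2$ can be broken into factors of width at most $w/2$ by passing to a subgroup of index at most $w^c$, as follows. If $M$ is nonabelian, or Lemma 4(a) applies to it, then $M$ is a direct product of between $2$ and $w$ transitively permuted subgroups. Take the kernel of $H_0$ on a system of maximal blocks, and use (F1). If Lemma 4(b) applies, take the kernel of $H_0$ on $M$. These kernels contain $R$.

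Break factors as long as one has width greater than a threshold $w_0$. The total width of the series is at most $\log|H/R|\le c\log n$. Broken factors with widths in $[2^j,2^{j+1})$ are never nested, so there are at most $2^{-j}c\log n$ of them. Therefore
$$\log|H:H_0|\le c\log n\sum_{2^{j+1}>w_0}(j+1)2^{-j}\le\log n$$
for a suitable $w_0=d^{O(1)}$. Intersecting the final series with $H_0$ gives a normal series with factors of order at most $(d!)^{w_0}$. ∎

In the next two lemmas we may therefore assume that $H/R$ is narrow. Indeed, $H_{x\to y}$ is the union of the sets $t(H_0)_{x\to t^{-1}y}$ over at most $n$ coset representatives $t$. Any given coset can be intersected with $H_0$ by (F4). We let $\beta\ge2$ be a bounded upper bound on the orders of the chief factors of $H/R$. It is also valid for all subgroups of $H/R$.

**Lemma 6 (gluing).** *Let a thin group $H/R$ act on a bundle over a small set $I$, and let $x,y$ be sections. Given all transporters $H_{x_i\to y_j}$, we can efficiently compute $H_{x\to y}$.*

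If the fibres are small, the required point transporters can be computed directly.

*Proof.* Let $R=N_0<\dots<N_s=H$ be a chief series. First, we can intersect cosets $aK$ and $bK'$ whenever $R\le K,K'\le H$. We compute $aK\cap bK'N_j$ for $j=s,\dots,0$, using that $K\cap K'N_{j-1}$ has index at most $\beta$ in $K\cap K'N_j$.

For $N_j$-orbits $u,v\subseteq I$, let
$$C(u,v)=\{h: hu=v,\ hx_i=y_{hi}\text{ for all }i\in u\}.$$
This set is empty or a coset, and for $j=0$ it is given. Call the $N_{j-1}$-orbits inside $u$ its *children*. There are at most $\beta$ of them. The stabilizer of $u$ induces on them a group normalizing a transitive group of order at most $\beta$. So the induced group has order at most $\beta^{1+\log\beta}$, which is bounded.

We can thus list the bijections $\pi$ from the children of $u$ to those of $v$ that are induced by $H$, and compute
$$C(u,v)=\bigcup_\pi\ \bigcap_{u'\text{ child of }u}C(u',\pi u').$$
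Finally, intersect the sets $C(u,u)$ over the $H$-orbits $u$. ∎

**Lemma 7.** *Let a thin group $H/R$ act affinely on an affine space $\Delta$ of small dimension over $\mathbb F_p$, where $p\le d$. Then $H_{x\to y}$ can be computed efficiently for $x,y\in\Delta$.*

*Proof.* We give a recursive algorithm in which the ground field $k$ may grow. Let $V$ be the translation space and $D=\dim_kV$. If $H$ fixes $x$ the problem is trivial, so assume it does not.

*Case 1: $V$ has a proper nonzero submodule $V'$.* Solve the problem in $\Delta/V'$. If the answer is a coset $tH'$, solve the problem for $H',x,t^{-1}y$ in $x+V'$.

If $V$ is irreducible, apply Lemma 4.

*Case 2: outcome (a).* Points of $\Delta$ are sections of a bundle with the $t$ fibres $\Delta/\bigoplus_{j\ne i}V_j$. Make $t^2$ recursive calls of dimension $D/t$, and apply Lemma 6.

*Case 3: outcome (b) with $t=[F:k]>1$.* Enumerate the at most $t$ cosets of $C_H(F)$. For each, recurse over $F$ in dimension $D/t$.

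*Case 4: $F=k$ and $D<\beta^4$.* By Lemma 4(2), $|H^V|$ is small. Enumerate the cosets of the kernel on $V$. This kernel acts by translations, so each coset is handled by linear algebra over $\mathbb F_p$.

*Case 5: $F=k$ and $D\ge\beta^4$.* Now $V=X_1\otimes\dots\otimes X_s$, with $B_i=\mathrm{End}\,X_i$ and $m_i^2\le\beta$. Every element of $H$ acts on $V$ as a tensor product of maps on the $X_i$. Put
$$Y_i=X_{i+1}\otimes\dots\otimes X_s,\qquad q_i=m_1\cdots m_i.$$
The group $H$ acts projectively and irreducibly on $Y_i$, and $N_i$ acts trivially in this projective action. Let $j$ be maximal with $\beta q_j^2<D$. Then
$$q_j^2\ge D/\beta^2\ge\sqrt D,\qquad(\dim Y_j)^2\le\beta^2D.\tag{1}$$

**From a point to a subspace.** Let $N$ be the first of the $N_i$ acting nontrivially on $\Delta$, so $|N^\Delta|\le\beta$. For $z\in\Delta$, let $W_j(z)$ be the least subspace $W\le Y_j$ such that
$$uz-z\in X_1\otimes\dots\otimes X_j\otimes W\quad\text{for all }u\in N.$$
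The map $z\mapsto W_j(z)$ is equivariant, and $\dim W_j(z)\le\beta q_j<\dim Y_j$. The fixed points of $N$, if any, form a proper $H$-invariant affine subspace. By irreducibility this is a single point, fixed by $H$. So $N$ moves $x$, and $W_j(x)\ne0$.

**Removing radicals.** For $W\le Y_{i-1}=X_i\otimes Y_i$, define the algebra
$$E(W)=\{e\in\mathrm{End}\,Y_i:(1\otimes e)W\subseteq W\}.$$
For $i>j$ put $W_i(z)=(\operatorname{rad}E(W_{i-1}(z)))\,Y_i$. This is a proper subspace of $Y_i$, depending equivariantly on $z$. Since $Y_s=k$, there is a first $i>j$ with $W_i(x)=0$. Fix this $i$. Then $W=W_{i-1}(x)$ is nonzero and proper, and $E=E(W)$ is semisimple.

**From a subspace to an operator.** By irreducibility, some generator $h$ of $H$ has $hW\ne W$. Suppose $hW=(1\otimes u)W$ for some $u\in\mathrm{GL}(Y_i)$. Then $u\notin E$. By the double centralizer theorem, we can choose $P\in\mathrm{End}\,Y_i$ that commutes with $E$ but not with $u$. If there is no such $u$, take $P=1$. Define
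$$\Phi\big((1\otimes v)W\big)=vPv^{-1}\qquad(v\in\mathrm{GL}(Y_i)),$$
and let $\Phi$ be $0$ on all other subspaces of $Y_{i-1}$.

The stabilizer of $W$ in $\mathrm{GL}(Y_i)$ lies in $E$, so $\Phi$ is well defined. It is $\mathrm{GL}(Y_i)$-equivariant, and $\Phi(hW)\ne\Phi(W)$. A subspace of $X_i\otimes Y_i$, with its $m_i$ coordinate maps to $Y_i$, is a quiver representation. So finding $u$ and evaluating $\Phi$ are module isomorphism problems, covered by (F5).

**Shrinking the group.** Let $K$ be the kernel of $H\to Q_i$, which has bounded index. Put
$$f_z(g)=\Phi\big(g^{-1}W_{i-1}(z)\big)\qquad(g\in H).$$
Since $K$ acts projectively trivially on $X_i$, the function $f_z$ is a section of the bundle induced from the $K$-module $\mathrm{End}\,Y_i$. It depends equivariantly on $z$. Compute $H_{f_x\to f_y}$ by Lemma 6, using $|H:K|^2$ *inner* recursive calls for $K$ on $\mathrm{End}\,Y_i$.

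This set contains $H_{x\to y}$. If it is nonempty, it is a coset $tH'$ of the stabilizer of $f_x$. Since $f_x$ is not constant, $H'<H$. Also $H'$ contains every element acting as a scalar on $V$. Finish with one *continuation* call for $H',x,t^{-1}y$.

**Running time.** Let $\lambda$ be the logarithm of the order of the image of $H$ in $\mathrm{PGL}_k(V)$. It does not increase in Cases 1–3, and it drops by at least $1$ in a continuation call.

In Case 5, Lemma 4(2) gives $\lambda\le c\log D$. The group $N_j^V$ spans an algebra of dimension $q_j^2$, so by (1) its projective image has order at least $\sqrt D$. Both $N_j$ and the scalars act trivially on $\mathrm{End}\,Y_i$. An inner call therefore has dimension at most $\beta^2D$ and parameter
$$\lambda'\le\lambda-\tfrac12\log D\le(1-\delta)\lambda,\qquad\text{where }1/\delta=d^{O(1)}.$$

By induction, the recursion tree has at most $D^2\tau(\lambda)$ leaves. Here $\tau(\lambda)=1$ for $\lambda<1$, and otherwise
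$$\tau(\lambda)=\tau(\lambda-1)+\gamma\,\tau((1-\delta)\lambda)$$
for a bounded $\gamma$. Cases 1–3 respect this bound because the squares of the dimensions of their calls sum to at most $D^2$. Unrolling gives $\tau(\lambda)\le2\gamma\lambda\,\tau((1-\delta)\lambda)$ for $\lambda\geq1$. Initially $\lambda\le c\log n$, so
$$\log\tau(\lambda)\le d^{O(1)}(1+\log\log n)^2\le d^{O(1)}+O(\log n).$$

The $\mathbb F_p$-dimension grows only in inner calls, by a factor of at most $\beta^2$. These calls are nested $O(\delta^{-1}\log(2+\lambda))$ deep, so by the same estimate the dimension stays small. Every call lowers $D$ or $\lambda$ by at least $1$, so the depth of the tree is small too. The work at each node is efficient. ∎

## 5. Finding a proper subgroup

**Proposition 8.** *Suppose we are given a subgroup $H\le G$ of index at most $n$ and a nonconstant colouring of $G/H$. Let $A$ be the stabilizer of the colouring in $G$. We can efficiently find a proper subgroup of $G$ containing $A$.*

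The proof occupies this section.

### 5.1 Probes and states

For any $H\le G$ and any $H$-set $Z$, an *$H$-probe* is a function $\xi:G\to Z$ with
$$\xi(agh)=h^{-1}\xi(g)\qquad(a\in A,\ g\in G,\ h\in H).$$
We store it on a transversal of $H$. Its set of values is $H$-invariant, and the value of a constant probe is fixed by $H$. A *colouring* is a probe with trivial action on $Z$. The input is such a probe.

Without knowing $A$, we can build new probes in three ways. We can restrict to a subgroup of $H$, or compose with an equivariant map. We can also *induce* to $J\ge H$, sending $g$ to the section $j\mapsto\xi(gj)$. Inducing preserves nonconstancy.

**Stopping rule.** If $\xi$ is a nonconstant $G$-probe and $z=\xi(1)$, then $A\le G_z<G$. Suppose $M\trianglelefteq G$ is transitive on the values, and we can compute transporters in $M$. For each generator $g$ of $G$, choose $u_g\in M$ with $u_gz=gz$. Then $M_z$ and the elements $u_g^{-1}g$ generate $G_z$, and we are done.

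A *site* of $L\le G$ is a homomorphism $\phi:L\to\mathrm{Aut}\,T$ whose image contains $\mathrm{Inn}\,T$, where $T$ is nonabelian simple. For $J\ge L$, the induced bundle has fibres $T_e\cong T$ for $e\in J/L$, and $J$ acts by automorphisms on $T^{J/L}=\prod_eT_e$. A $J$-invariant diagonal of this product gives an extension of $\phi$ to $J$. An extension of $\phi$ to $L'\le J$ identifies each $T_{jL}$ equivariantly with $T_{jL'}$.

A *state* is a nonconstant probe of one of four types.

* **Type 0.** An $H$-probe with values in an affine space over an irreducible $\mathbb F_pH$-module $U$. A given normal subgroup of $H$ induces exactly the full translation group.
* **Type 1.** An $L$-probe with values in a set on which $L$ acts through a site, with $\mathrm{Inn}\,T$ transitive.
* **Type 2.** An $H$-probe whose values are mutually conjugate diagonals of $T^{H/L}$, for a site of some $L<H$.
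* **Type 3.** An $L$-probe whose values are isomorphisms $T\to T'$ that agree modulo inner automorphisms. Here $L$ acts through two sites whose joint image contains $\mathrm{Inn}\,T\times\mathrm{Inn}\,T'$.

The *size* of a state is $|G:H|\dim U$ in type 0, and $|G:L|$ otherwise. One state *improves* another if it is lexicographically smaller in size, then type, then (for type 0) the index $|G:H|$. All sizes and indices below will be at most $n$.

We use the following observation twice.

**(S)** *Suppose the values of an $L$-probe form a set of at least two points, on which $L$ induces a group with a transitive nonabelian simple normal subgroup $T$. Then we obtain a state of type 1 or 3 and size $|G:L|$. It has type 1 if the induced group is almost simple.*

To see this, pass to a system of maximal blocks, on which $T$ is still transitive and faithful. If the centralizer $T'$ of $T$ in this primitive group is trivial, we have type 1. Otherwise $T'$ is transitive, so $T$ and $T'$ are both regular. Each point stabilizer in $T\times T'$ is then the graph of an isomorphism $T\to T'$, which gives type 3.

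### 5.2 Producing states

**Lemma 9.** *Let $\xi$ be a nonconstant $H$-probe, and let $R\trianglelefteq H$ act trivially on its values. Suppose transporters between values can be computed efficiently. Then we can efficiently find either a nonconstant colouring of $G/H$, or a state of size $|G:H|w$, where $w$ is the width of a chief factor of $H/R$. If that factor is abelian, the state has type 0.*

*Proof.* If the values lie in several orbits, colour by orbit. Otherwise identify the set of values with $H/K$, where $R\le K<H$. In a chief series from $R$ to $H$, take the factor $M/N$ with $MK=H\ne NK$. Map the values to $\Delta=H/NK$, on which $M/N$ is transitive.

If $M/N$ is abelian, its point stabilizer is $H$-invariant and hence trivial. So $\Delta$ is an affine space over $M/N$, and we have type 0.

Otherwise write $M/N=T_1\times\dots\times T_w$, and let $L$ be the normalizer of $T_1$ in $H$. It has index $w$. Since $K$ permutes the factors transitively, a point stabilizer in $M/N$ projects either onto every factor or onto none.

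If it projects onto none, map each point to its orbit under $T_2\cdots T_w$, restrict to $L$, and apply (S).

If it projects onto all, then by (F3) it is a product of strips, each involving at least two factors. Their supports form an $H$-invariant partition that does not depend on the point. Let $H^*$ be the stabilizer of the support containing $T_1$. Restrict to $H^*$, and map each point to the strip of its stabilizer on that support. This gives type 2. ∎

**Lemma 10.** *A nonconstant colouring of $G/H$ efficiently yields a state of size less than $|G:H|$.*

*Proof.* Necessarily $H<G$. Induce to a minimal overgroup $J$ of $H$, and let $m=|J:H|$. The values are now strings on $J/H$. The primitive group $J^{J/H}$ is thin by (F1), so Lemma 6 computes transporters. By Lemma 9 and (F6), we obtain a state of size at most $|G:J|(m-1)<|G:H|$, or a nonconstant colouring of $G/J$. In the second case, repeat. ∎

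From now on, whenever Lemma 9 returns a colouring, we convert it by Lemma 10. Together with (F6), this gives:

**(P)** *Let $H$ be maximal in $J$. Suppose the core of $H$ in $J$ acts trivially on the values of a nonconstant $J$-probe, and these values are affine points or sections of a small bundle. Then we obtain a state of size less than $|G:H|$.*

The transporters needed here come from Lemma 7 or Lemma 6.

**Lemma 11.** *A nonconstant $H$-probe with values in a $D$-dimensional affine $H$-space over $\mathbb F_p$, where $p\le d$ and $|G:H|D\le n$, efficiently yields a state of size at most $|G:H|D$.*

*Proof.* Let $U$ be the translation space, and suppose it has a proper nonzero submodule $U'$. Either the probe is nonconstant modulo $U'$, or its values lie in one invariant coset of $U'$. Both cases lower $D$. So assume $U$ is irreducible, and apply Lemma 4.

In case (a), write $U=U_1\oplus\dots\oplus U_t$. Restrict to the stabilizer of $U_1$ and factor out the other summands. The probe remains nonconstant, because the $H$-translates of this projection separate points. The product $|G:H|D$ is unchanged, and we repeat.

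In case (b), the kernel $C$ of $H$ on $U$ acts by translations, and these form a submodule. If it is all of $U$, we have a state of type 0. Otherwise $C$ acts trivially. Then $H/C$ is thin, and Lemmas 7, 9 and 4(3) give the result. ∎

### 5.3 Improving a state of type 0

**Lemma 12.** *Given a state of type 0, we can efficiently stop or improve it.*

*Proof.* If $H=G$, use the stopping rule. Otherwise induce to a minimal overgroup $J$ of $H$. The new values lie in an affine space $\Delta'$, the product of $m=|J:H|$ translates of the original space $\Delta$. If the core $N$ of $H$ in $J$ acts trivially on $\Delta'$, use (P).

Otherwise take a chief series of $J$ through $N$, and let $M\le N$ be its first term acting nontrivially on $\Delta'$. Then $M^\Delta$ is a nontrivial normal subgroup of the primitive affine group $H^\Delta$, so it contains all translations. It is also a direct power of a simple group, so it is abelian. The translation group is self-centralizing, so it equals $M^\Delta$.

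By conjugation, $M$ acts on all of $\Delta'$ by translations. These form a nonzero irreducible $J$-module $W$. If the probe is constant modulo $W$, it is a state of type 0 for $J$, with no greater size and with smaller index. Otherwise apply Lemma 11 to $\Delta'/W$. This gives a state of size at most
$$|G:J|(m\dim U-\dim W)<|G:H|\dim U.\qquad∎$$

### 5.4 Two lemmas on sites

**Lemma 13.** *Consider a state of type 1, 2 or 3. In type 2, assume $L$ is maximal in $H$. We can efficiently do one of the following:*

* **(a)** *stop, or find a state of smaller size;*
* **(b)** *extend one of the sites to a minimal overgroup $L'$ of $L$;*
* **(c)** *in type 3 only, find $J>L$ with $L\trianglelefteq J$, an equivariant permutation $\sigma$ of $J/L$ consisting of one cycle, and an equivariant family of isomorphisms $T'_e\to T_{\sigma e}$.*

*Proof.* Choose a chain $L=H_0<H_1<\dots<H_t=G$ with each term maximal in the next. In type 2 take $H_1=H$. Let $\Pi_j$ be $T^{H_j/L}$, multiplied in type 3 by $(T')^{H_j/L}$.

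Call $H_j$ *free* if we have a normal subgroup of it that acts on $\Pi_j$ exactly as $\mathrm{Inn}(T^{H_j/L})$, or exactly as $\mathrm{Inn}((T')^{H_j/L})$. The group $H_0$ is free. If $G$ is free, induce the probe to $G$. The normal subgroup is transitive on the values, and its transporters can be computed coordinate by coordinate. So the stopping rule applies.

Suppose $H_{j-1}$ is free, say for $T$, and let $N$ be its core in $H_j$. If $N$ acts trivially on $\Pi_j$, induce to $H_j$ and use (P). Here a diagonal is encoded by its isomorphisms between pairs of factors, so the values are sections of a small bundle.

Otherwise take a chief series of $H_j$ through $N$. Let $M\le N$ be its first term acting nontrivially on $\Pi_j$.

*Claim: $M$ acts on $\Pi_j$ by inner automorphisms.* By conjugation, it suffices to consider $\Pi_{j-1}$. Let $Q$ and $\bar M$ be the groups that $H_{j-1}$ and $M$ induce on it. Then $S=\mathrm{Inn}(T^{H_{j-1}/L})$ is a minimal normal subgroup of $Q$. The group $\bar M$ is normal in $Q$ and is a direct power of a simple group. So $S$ is either a direct factor of $\bar M$ or commutes with it. In both cases $\bar M\le S\times C_Q(S)$.

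An element of $C_Q(S)$ fixes every $e$ and acts trivially on $T_e$. In type 3 it also preserves an isomorphism $T_e\to T'_e$ modulo inner automorphisms, so it is inner on $T'_e$. This proves the claim.

Regard $M^{\Pi_j}$ as a subgroup of $\Pi_j$. Its projection to each factor is invariant under the inner automorphisms of that factor, so it is trivial or surjective. By (F3), $M^{\Pi_j}$ is a product of strips. It is a chief factor of $H_j$, so $H_j$ permutes the strips transitively. There are three possibilities.

* The strips are single factors. Then $H_j$ is free, and we move up the chain.
* Some strip contains two factors belonging to the same site. Take the strip through that site's factor over the base point $L$. Its stabilizer in $H_j$ properly contains $L$, and its action on the strip extends the site. Restricting to a minimal overgroup gives (b).
* Each strip joins one $T'_e$ with one $T_{\sigma e}$. Then $\sigma$ commutes with $H_j$. It has no fixed point, since $L$ induces $\mathrm{Inn}\,T\times\mathrm{Inn}\,T'$ and so preserves no diagonal of $T\times T'$. The cycle of $\sigma$ through $L$ is a block, and its stabilizer $J$ acts on it as a regular cyclic group. This gives (c). ∎

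The next lemma uses the following setting. Let $L\le L'\le J$ with $L<J$, and let $\phi$ be a site of $L'$. Take a $J$-invariant set of *arcs* $(e,e')\in(J/L)^2$ that includes all *loops* $(e,e)$. Regard an arc as going between the images of $e$ and $e'$ in $J/L'$. Assume that the resulting directed multigraph on $J/L'$ is strongly connected.

A *connection* assigns to each arc from $v$ to $v'$ an isomorphism $T_v\to T_{v'}$, with the identity on the loops $(e,e)$. The *transport* along a walk is the composite of these isomorphisms.

**Lemma 14.** *Suppose $J^{J/L}$ is thin, and either $L<L'$ or $L=L'\trianglelefteq J$. Let $\xi$ be a nonconstant $J$-probe whose values are connections agreeing on each arc modulo inner automorphisms. We can efficiently find a state of size at most $|G:L|$. If equality holds, its type is at most 2, and is 0 when $L<L'$.*

*Proof.* Let $\Lambda^+$ be the kernel of $J$ on $J/L$, and let $\Lambda=\Lambda^+\cap\phi^{-1}(\mathrm{Inn}\,T)$. The common class of the values modulo inner automorphisms is $J$-invariant. So the outer automorphisms that an element of $\Lambda^+$ induces on the various $T_v$ correspond under transport. By connectivity, $\Lambda\trianglelefteq J$, and $J$ acts on $\Lambda^+/\Lambda\le\mathrm{Out}\,T$ by conjugations within $\mathrm{Out}\,T$.

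Hence $J/\Lambda$ is thin. By (F2) and (F6), each of its chief factors has width less than $|J:L|$, or is abelian of width at most $2\le|J:L|$. By Lemma 9, it therefore suffices to find

> (∗) a nonconstant $J$-probe with efficiently computable transporters, on whose values $\Lambda$ acts trivially.

If $\phi(\Lambda)=1$, then $\xi$ satisfies (∗), by Lemma 6. So assume $\phi(\Lambda)=\mathrm{Inn}\,T$.

For a connection, let $r$ be the least length for which two walks of that length, with the same ends, have different transports. If all walks of length $|J:L'|$ are consistent, then all walks are, and we put $r=\infty$. There are boundedly many possible transports between two vertices, so $r$ can be computed by dynamic programming. It is constant on $J$-orbits. If it varies among the values of $\xi$, it gives a nonconstant colouring of $G/J$, and Lemma 10 applies. So assume it is constant.

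If $r=\infty$, the transports of each value define a diagonal of $T^{J/L'}$, which determines that value. These diagonals are conjugate. We obtain a state of type 2 and size $|G:L'|$.

Now let $r<\infty$, and let $v_0$ be the vertex $L'$. Consider arcs $a$ whose tail is reachable from $v_0$ in $r-1$ steps. Let $\theta_a$ be the transport along a walk of length $r$ from $v_0$ ending in $a$. It does not depend on the walk, by minimality of $r$. For pairs of such arcs with a common head, record
$$(a,a')\longmapsto\theta_{a'}^{-1}\theta_a\in\mathrm{Aut}\,T.$$
Applying this construction to $\xi$ gives an $L'$-probe $\eta$ whose values are such tables.

Since $J$ is transitive on vertices, some value of $\eta$ has a nonidentity entry. The group $\Lambda$ acts on tables by simultaneous conjugation with $\mathrm{Inn}\,T$, so it moves that value. Let $\bar\eta(g)$ be the $\Lambda$-orbit of $\eta(g)$.

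If $\bar\eta$ is constant, then (S) applied to $\eta$ gives a state of size $|G:L'|$. When $L=L'\trianglelefteq J$, the group $L$ fixes all arcs and acts through $\phi$, so this state has type 1.

Suppose finally that $\bar\eta$ is nonconstant. The group $L'$ acts on tables through the thin quotient $L'/(\Lambda\cap\ker\phi)$. So Lemma 6 computes transporters between tables. Multiplying them by $\Lambda$ gives transporters between values of $\bar\eta$. Induce $\bar\eta$ to $J$ and apply Lemma 6 to $J/\Lambda$. This gives (∗). ∎

### 5.5 Improving the other states

**Lemma 15.** *Given a state of type 1, 2 or 3, we can efficiently stop or improve it.*

*Proof.* **Type 1.** By Lemma 13, we may assume that the site extends to $\phi':L'\to\mathrm{Aut}\,T$, with $L$ maximal in $L'$. Induce to $L'$. Let $R$ be the intersection of $\ker\phi'$ with the core of $L$ in $L'$. Then $R$ acts trivially on the values, and $L'/R$ is thin. Each chief factor of $L'/R$ has width less than $|L':L|$, or is abelian of width at most $2$. Lemmas 6 and 9 give a smaller state, or one of equal size and type 0.

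**Type 3.** Apply Lemma 13. In outcome (c), induce to $J$, and compose each $T_e\to T'_e$ with the given map $T'_e\to T_{\sigma e}$. With loops added, the values become connections on a directed cycle. Lemma 14, with $L'=L$, gives an improvement.

In outcome (b), we may assume by inverting the values that the site of $T'$ extends to $L'$. Induce to $L'$. A value is now a family $(x_e:T_e\to T')_{e\in L'/L}$. Map it to the diagonal
$$\{(x_e^{-1}(t))_e:t\in T'\}.$$
If the resulting probe is nonconstant, it is a state of type 2 and the same size. If it is constant, its value is an invariant diagonal. This extends the other site to $L'$ and identifies all the $x_e$. We obtain a state of type 3 and size $|G:L'|$.

**Type 2.** Choose a minimal overgroup $H^*\le H$ of $L$. Restrict to $H^*$ and project the diagonals to $T^{H^*/L}$. Suppose the result is constant. Then $H^*<H$, and its value extends the site to $H^*$. The original values lie in the product of the translates of this diagonal, so they are conjugate diagonals of $T^{H/H^*}$. This is a smaller state.

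Otherwise we continue with the projected probe, so we may assume that $L$ is maximal in $H$. By Lemma 13, we may also assume that the site extends to a minimal overgroup $L'$ of $L$.

Put $J=\langle H,L'\rangle$ and induce to $J$. Take as arcs all pairs of points of $J/L$ lying in a common coset of $H$. The multigraph on $J/L'$ is strongly connected, because $H$ and $L'$ generate $J$. The induced values are connections on it, and they agree modulo inner automorphisms. Lemma 14 now gives an improvement, provided $J^{J/L}$ is thin.

If $H=L'$, this group is primitive, hence thin. Otherwise $H$ and $L'$ are both proper in $J$. Choose maximal subgroups $J_1\ge L'$ and $J_2\ge H$ of $J$, and let $N$ be the intersection of their cores. By (F1), $J/N$ is thin.

If $N\cap L'\not\le L$, then $L'=(N\cap L')L\le J_2$, contradicting $J=\langle H,L'\rangle$. So $N\cap L'\le L$, and likewise $N\cap H\le L$. Thus $N\cap L=N\cap L'=N\cap H$ is normal in $J$, and it acts trivially on $J/L$. Since $|N:N\cap L|\le|J:L|\le n$, the group $J^{J/L}$ is thin. ∎

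*Proof of Proposition 8.* Lemma 10 gives a state of size less than $n$. Apply Lemmas 12 and 15 until we stop. There are $O(n^2)$ improvements. Sizes never exceed $n$, and no step calls this loop recursively. So a single small bound covers the cost of every step. ∎

## 6. Proofs of the theorems

### Hypergraphs

*Proof of Theorem 3.* It suffices to compute stabilizers. Indeed, add one new fixed point to every edge, and let $G\wr\mathrm{Sym}(2)$ act on the disjoint union of the two hypergraphs. A stabilizer element swapping the halves gives a transporter.

So let $A$ be the stabilizer of $\mathcal E$, and suppose $A<G$. We construct a nonconstant $A$-invariant colouring of a small coset space of $G$. After padding the domain with fixed points, Proposition 8 gives a proper subgroup containing $A$. We replace $G$ by this subgroup, on the original domain, and repeat at most $\log n!$ times. We may assume $m\le n$, again by padding.

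For a set $U$ of points, let
$$\xi_U(g)=\{e\cap U:e\in g^{-1}\mathcal E\}.$$
This is an $H$-probe for every $H$ stabilizing $U$. Call $U$ *quiet* if $\xi_U$ is constant. Translates of quiet sets are quiet, and the whole domain is not quiet.

*It suffices to find a subgroup $H$ of small index and a non-quiet union of $H$-invariant quiet sets.* Taking the first non-quiet partial union, we may assume $U=U_1\cup U_2$ with $U_1,U_2$ quiet. Every $\xi_U(g)$ is then a subset of the $H$-set
$$\{e_1\cup e_2:e_1\in\xi_{U_1}(1),\ e_2\in\xi_{U_2}(1)\},$$
which has at most $m^2$ elements. For some $e$ in this set, the truth of "$e\in\xi_U(g)$" depends on $g$. This is a nonconstant colouring of $G/H_e$.

If all $G$-orbits are quiet, take $H=G$. Otherwise start with a non-quiet orbit $U$ and $H=G$. Choose a system of maximal blocks of $H$ on $U$. If its blocks are not quiet, replace $U$ by one of them and $H$ by its stabilizer, and repeat. The index of $H$ stays at most $n$. If we reach $|U|=1$, then $\xi_U$ is itself a colouring.

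Otherwise we reach a system of quiet blocks. Let $R$ be the kernel of $H$ on it. Lemma 5 gives a narrow group $H_0/R$, with a chief series $R=N_0<\dots<N_s=H_0$. Consider the unions of the $N_j$-orbits of blocks. If those for $j=s$ are all quiet, use $H_0$. If not, take a non-quiet one with $j$ minimal. It is a union of quiet children. As in Lemma 6, its stabilizer in $H_0$ induces a bounded group on the children. So the subgroup stabilizing each child has small index, as required. ∎

### Bounded degree

*Proof of Theorem 1.* A string is a hypergraph: adjoin the letters as fixed points, and pair each position with its letter. Luks's reduction from graphs of maximum degree $d$ to string isomorphism for $\Gamma_d$-groups runs in polynomial time, independently of $d$ [GNS, Theorem 8.1]. Now apply Theorem 3. ∎

### Excluded topological subgraphs

The *$t$-stable partition* of a vertex- and arc-coloured graph is obtained by alternating colour refinement with splitting all classes of size at most $t$ into singletons. Equivalently, it is the coarsest equitable refinement of the vertex colouring that has no class of size in $[2,t]$. The closure $\mathrm{cl}_t(X)$ is the set of vertices in singleton classes after the vertices of $X$ are individualized.

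We use three known results, with a suitable $t=O(h^5)$.

* **(T1)** [N2, Theorem 1.2] In a connected graph with no topological $K_h$, one can compute in polynomial time an isomorphism-invariant colouring $\chi$ of vertex pairs and an isomorphism-invariant set $X\ne\emptyset$ with the following property. For every $v\in X$ we have $X\subseteq\mathrm{cl}_t(\{v\})$ in the complete graph coloured by $\chi$ and adjacency.
* **(T2)** [GNW, Theorem 4.1] In a graph with no topological $K_h$, for any set $X$, every component left after deleting $\mathrm{cl}_t(X)$ has fewer than $h$ neighbours.
* **(T3)** [N3, Theorem 3.3] Given two coloured graphs, one can compute a coset of a $\Gamma_t$-group, consisting of bijections between their $t$-stable partitions, that contains all bijections induced by isomorphisms. This takes polynomial time with an oracle for hypergraph isomorphism under $\Gamma_t$-groups.

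*Proof of Theorem 2.* We follow the decomposition strategy of [GNW, N2]. Define *pieces* recursively, starting with the components of both input graphs. Each piece is a connected vertex set $Z$ whose neighbourhood $S$ has fewer than $h$ vertices.

Let $Y$ be the graph induced on $Z\cup S$. Apply (T1) to the graph induced on $Z$, obtaining $X$ and $\chi$. Let $B=\mathrm{cl}_t(X\cup S)$, computed in $Y$. The components of $Y-B$ are the *child pieces*, and by (T2) each has fewer than $h$ neighbours. The sets $B\cap Z$ are nonempty and pairwise disjoint, so there are at most $2n$ pieces.

Working by increasing piece size, we decide for all pieces $Z_1,Z_2$ and all bijections $S_1\to S_2$ whether the bijection extends to an isomorphism $Y_1\to Y_2$.

Fix $v_1\in X_1$ and try every $v_2\in X_2$. Colour the complete graph on $V(Y_i)$ by adjacency and by $\chi_i$. Individualize $v_i$ and the vertices of $S_i$, consistently with the given bijection. Let $\mathcal P_i$ be the $t$-stable partition. Its restriction to $Z_i$ is equitable and has no class of size in $[2,t]$. So by (T1), all vertices of $X_i$ are singletons in $\mathcal P_i$. By the same characterization applied in $Y_i$, all vertices of $B_i$ are singletons.

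By (T3) and Theorem 3, we obtain a $\Gamma_t$-coset of bijections $\mathcal P_1\to\mathcal P_2$. On $\mathcal P_i$, record the following as coloured tuples:

* the set $B_i$, the labelled vertices of $S_i$, and the edges inside $B_i$;
* each ordering $\bar s$ of the neighbourhood of a child piece, coloured by the multiset of isomorphism types, relative to $\bar s$, of the child pieces with that neighbourhood.

These types are already known, and there are at most $h!\,n^{O(1)}$ tuples. A bijection preserving the coloured tuples gives a map $B_1\to B_2$ that extends over the children to a required isomorphism. Conversely, every required isomorphism taking $v_1$ to $v_2$ induces such a bijection in the coset.

Encode a tuple $(u_1,\dots,u_j)$ of colour $a$ as the hyperedge $\{(u_1,1),\dots,(u_j,j),a\}$, with the colours as fixed points. Theorem 3 decides whether a suitable bijection exists in time $2^{h^{O(1)}}n^{O(1)}$. Finally, compare the multisets of isomorphism types of the components of the two graphs. ∎
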